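\documentclass[11pt]{article}
\usepackage[margin=1.05in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{microtype}
\usepackage[hidelinks]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\EQ}{\mathbb E_{Q_n}}
\newcommand{\Prob}{\mathbb P}
\newcommand{\En}{\mathcal E}
\newcommand{\Bil}{\mathcal B}
\newcommand{\eps}{\varepsilon}
\newcommand{\av}[1]{\langle #1\rangle}
\title{Long-range order for a planar vector Gaussian free field\\
conditioned to avoid a ball}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle
\begin{abstract}
We study the $\R^m$-valued discrete Gaussian free field, $m\ge2$, on a
two-dimensional box with zero boundary values, conditioned to avoid a fixed
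ball at every site. We prove that the continuous $O(m)$ symmetry is
spontaneously broken. The spin correlation of any two sites is bounded below
uniformly in the size of the box, and every half-plane limit is a mixture of
Gibbs states with nonzero magnetization. At distance $d$ from the boundary,
the field equals $2\log d$ times one global random unit vector, up to an
error $(\log d)^{1/2+o(1)}$. The transverse components converge to Gaussian
free fields with Neumann boundary conditions. The results hold for every
radius, and also for arbitrarily weak repulsive potentials. The proof uses
Gaussian isoperimetry, the diamagnetic inequality, and a summation of the
spin current over scales.
\end{abstract}

\section{Introduction and results}

A vector Gaussian free field conditioned to avoid a ball is a
nearest-neighbour ferromagnet with a continuous symmetry. In two dimensions,
the Mermin--Wagner theorem~\cite{MW,FP} forbids long-range order for such
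systems when the spins are bounded. Entropic repulsion, however, makes the
spins long. Korzhenkova and Sep\'ulveda~\cite{KS} imposed the constraint on
an interior subdomain of a box of side $n$. They found a norm of $2\log n$
and alignment at mesoscopic distances. Pei~\cite{Pei} then identified the
macroscopic profile, and so obtained alignment at macroscopic distances
outside a set of sites of density zero.

In those results the constraint is kept at distance of order $n$ from the
boundary. The constrained field escapes to infinity, and no Gibbs state
survives in the limit. It is therefore natural to ask whether freezing is a
finite-size effect or true symmetry breaking. We impose the constraint at
every site, so that the field is tight near the boundary and has
infinite-volume limits. We prove that the symmetry is broken in these limits.

Put $\Lambda=(-1/2,1/2)^2$ and $\Lambda_n=[-n/2,n/2]^2\cap\Z^2$, and fix
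$m\ge2$. Under $\Prob$, the field $\varphi:\Z^2\to\R^m$ vanishes off
$\Lambda_n$ and has density proportional to
\[
 \exp\Bigl\{-\frac\beta2\sum_{\{x,y\}:\,x\sim y}
          |\varphi(x)-\varphi(y)|^2\Bigr\},\qquad \beta=\frac1{2\pi}.
\]
This is the normalization of~\cite{Pei}. Each coordinate has covariance
$G=(\beta L)^{-1}$, with $L$ the Dirichlet graph Laplacian. Fix a
nondecreasing function $\omega:[0,\infty)\to[0,1]$ such that
$\omega(\rho)<1=\omega(R)$ for some $0<\rho<R$, and define
\[
 Q_n(d\varphi)\ \propto\ \prod_{x\in\Lambda_n}\omega(|\varphi(x)|)\,
        \Prob(d\varphi).
\]
The choice $\omega=\mathbf1_{[R,\infty)}$ gives the field conditioned to
avoid the ball of radius $R$. One may also take $\omega$ smooth and uniformly
close to one. Let $d(x)$ be the sup-norm distance from $x$ to
$\Z^2\setminus\Lambda_n$, and set
\[
 \ell(x)=\log(2+d(x)),\qquad
 \sigma(x)=\frac{\varphi(x)}{|\varphi(x)|},\qquad
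 U_n=\frac{\sum_x\varphi(x)}{|\sum_x\varphi(x)|}.
\]
The direction $U_n$ of the total magnetization is uniform on $S^{m-1}$.

\begin{theorem}\label{thm:main}
For every $\eps>0$ and $p\ge1$ there is $C<\infty$ such that, for all $n$
and all $x\in\Lambda_n$,
\begin{equation}\label{eq:profile}
 \bigl\|\varphi(x)-2\ell(x)U_n\bigr\|_{L^p(Q_n)}\le C\,\ell(x)^{1/2+\eps}.
\end{equation}
Moreover, there is long-range order:
\begin{equation}\label{eq:LRO}
 \inf_n\ \min_{x,y\in\Lambda_n}\EQ[\sigma(x)\cdot\sigma(y)]>0 .
\end{equation}
\end{theorem}

The error in \eqref{eq:profile} depends only on the distance to the boundary.
In \eqref{eq:LRO} the sites may be opposite corners of the box, where the
field is of order one. The exponent $1/2$ cannot be lowered, by the following
two-sided estimate.

\begin{corollary}\label{cor:rate}
If $d(x)\le d(y)$ and $|x-y|_\infty\ge d(x)$, then for every $\eps>0$,
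\[
 c\,\ell(x)^{-1}\le1-\EQ[\sigma(x)\cdot\sigma(y)]\le C_\eps\,\ell(x)^{-1+\eps}.
\]
\end{corollary}

\begin{corollary}\label{cor:gibbs}
Translate $\Lambda_n$ so that the midpoint of its bottom row is $(0,1)$.
The translated measures $Q_n$ are tight. Every limit point has the form
$\int_{S^{m-1}}\mu_e\,de$, where the $\mu_e$ are mutually singular Gibbs
states on the half-plane $\{x_2\ge1\}$ with zero boundary values, and
\[
 \E_{\mu_e}\sigma(x)=M(x)\,e,\qquad \inf_xM(x)>0,\qquad
 \lim_{x_2\to\infty}M(x)=1 .
\]
\end{corollary}

We also identify the Goldstone modes. Write $\Pi_e$ for the orthogonal
projection onto $e^\perp$. For $\chi\in C_c^\infty(\Lambda)$ with
$\int\chi=0$, let $f_\chi$ solve $-\Delta f_\chi=\chi$ with Neumann boundary
conditions. Let $\Phi$ have $m$ independent coordinates, each a Neumann
Gaussian free field with covariance
$2\pi\int_\Lambda\nabla f_\chi\cdot\nabla f_{\chi'}$. Set
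\[
 Y_n(\chi)=\frac1{n^2}\sum_{x\in\Lambda_n}\chi(x/n)\varphi(x),\qquad
 X_n(\chi)=\Pi_{U_n}Y_n(\chi).
\]

\begin{theorem}\label{thm:neumann}
Under $Q_n$, the pair $(U_n,X_n)$ converges in finite-dimensional
distributions to $(U,\Pi_U\Phi)$, where $U$ is uniform on $S^{m-1}$ and
independent of $\Phi$.
\end{theorem}

Thus the transverse field forgets the Dirichlet condition imposed on the
lattice.

The mechanism is as follows. At distance $e^k$ from the boundary the norm is
about $2k$. The direction should then turn by about $1/k$ from one scale to
the next, and $\sum k^{-2}$ is finite. There are two obstacles to a proof.
First, a constraint reaching the boundary has a cost of surface order, as is
known for a scalar wall~\cite{Deu,DG}. Large deviations at speed
$(\log n)^2$, which underlie~\cite{Pei}, then give no information. Second,
$\sum k^{-1}$ diverges, so even optimal estimates on each scale are not
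enough. We need cancellation between scales.

We obtain it from the spin current $\varphi\wedge\nabla\varphi$, which the
diamagnetic inequality controls in any geometry. Section~\ref{sec:one} proves
a rough form of order on one scale. Section~\ref{sec:linear} uses it to show
that the change of direction is a linear function of the current, up to a
summable error. Section~\ref{sec:sum} adds the scales. Reflection positivity,
the classical route to continuous symmetry breaking~\cite{FSS}, is not used.

The scalar interior problem was treated by Bolthausen, Deuschel and
Giacomin~\cite{BDG}, with recent refinements in~\cite{FLW,FLM}. From~\cite{KS}
we take two ideas: to bound the norm above by comparison with a scalar wall,
and below by the absence of holes in the range of the free field. We need both
in sharper form and prove them here. The diamagnetic inequality for lattice
fields is due to Brydges, Fr\"ohlich and Seiler~\cite{BFS}. See~\cite{EL} for
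related fluctuation bounds in abelian spin models.

\section{The three inputs from correlation inequalities}\label{sec:inputs}

Constants may depend on $m$, $\omega$ and fixed parameters such as $\eps$ and
$p$, but never on $n$ or on sites. For a finite set $b\subset\Z^2$, let
$\av f_b$ be the average of $f$, let $\|f\|_b^2=\av{|f|^2}_b$, and let
$\En_b(f)$ be the sum of $|\nabla f|^2$ over the edges inside $b$. Edges $xy$
are oriented in the positive coordinate directions, and
$\nabla_{xy}f=f(y)-f(x)$. Write $B(z,t)=\{x:|x-z|_\infty\le t\}$, and
$\partial$ for the outer vertex boundary.

Local statements concern a site $z$ with $d(z)$ larger than a constant. We put
\[
 r=\lfloor d(z)/10\rfloor,\qquad k=\log r,\qquad B_j=B(z,jr),\qquad
 a=\av\varphi_{B_1},\qquad V=a/|a| .
\]
Let $H_tf$ be the harmonic extension to $B(z,t)$ of the values of $f$ on
$\partial B(z,t)$. An event is \emph{overwhelming} if its complement has
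probability $O(k^{-A})$ for every $A$, uniformly in $n$, $z$ and any auxiliary
indices. An intersection of $k^C$ such events is overwhelming. We write
$X\prec y$, or $X=O_\prec(y)$, if $\|X\|_{L^p(Q_n)}\le C_{\eps,p}k^\eps y$
for all $\eps>0$ and $p\ge1$. Then $\{|X|\le k^\eps y\}$ is overwhelming for
each $\eps$. The converse holds if every $L^p$ norm of $X/y$ is $O(k^C)$.

We use standard discrete potential theory~\cite{LL}. Comparison with a
half-plane gives
\begin{equation}\label{eq:green}
 c\le G(x,x)\le\ell(x)+C\quad(x\in\Lambda_n),\qquad
 G(x,y)\le\log\frac r{1+|x-y|}+C\quad(x,y\in B_9).
\end{equation}
Harmonic measure on the boundary of a box of size $s$, seen from a point at
distance of order $s$ from that boundary, has masses at most $C/s$. We also
use Harnack's inequality and the interior estimates for harmonic functions and
their gradients. On a rectangle $b$ with sides of order $s\ge2$,
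\begin{equation}\label{eq:poincare}
 \|f-\av f_b\|_b^2\le C\En_b(f),\qquad
 \max_{x,y\in b}|f(x)-f(y)|^2\le C\En_b(f)\log s .
\end{equation}

The first input localizes the cost of the conditioning. For the FKG and
Griffiths inequalities, see~\cite{FV}.

\begin{lemma}\label{lem:local}
\textup{(a)} Under $Q_n$, the law of $\varphi-H_{9r}\varphi$ is at most
$e^{Ck^2}$ times the law of the zero-boundary free field on $B_9$. With
overwhelming probability, at most $k^3$ sites of $B_9$ have
$|\varphi|\le\rho$.

\textup{(b)} Let $6r\le t\le7r$, and let $\phi$ be a scalar free field on
$B(z,t)$ with nonnegative boundary values. Let $\nu$ be its law reweighted by
$\prod_x\omega_x(|\phi(x)|)$, where each $\omega_x:[0,\infty)\to[0,1]$ is
nondecreasing and $\omega_x(R)=1$. Then
$\nu(\phi(z)>\lambda)\ge\Prob(\phi(z)>\lambda)$ for $\lambda\ge0$.
If $H_t\phi\ge2k-T$ on $B_5$ with $T\ge1$, then the $\nu$-law of
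$\phi-H_{5r}\phi$ is at most $e^{CT^2}$ times the law of the zero-boundary
free field on $B_5$.
\end{lemma}
\begin{proof}
Consider a scalar free field with nonnegative boundary values. Given $|\phi|$,
its signs form a ferromagnetic Ising model with nonnegative external field.
The density of $|\phi|$ is the Ising partition function times one-site
factors. By Griffiths' inequalities, the mixed second derivatives of its
logarithm are nonnegative. Hence $|\phi|$ is positively associated. By
independence, so is the family $(|\varphi^i(x)|)_{i,x}$ under $\Prob$.
Griffiths' inequalities also show that $\Prob(\phi(z)>\lambda\mid|\phi|)$ is
increasing in $|\phi|$. This gives the first claim of (b).

Let $B=B_9$ in (a) and $B=B_5$ in (b). Let $W$ and $W'$ be the products of the
weights inside and outside $B$, and let $\zeta$ be the zero-boundary part of
the field in $B$. Association gives $\E[WW']\ge\E W\,\E W'$. Since $\zeta$ is
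independent of $W'$ and $W\le1$, the reweighted probability of
$\{\zeta\in S\}$ is at most $\Prob(\zeta\in S)/\E W$. In (a), the probability
of more than $k^3$ sites with $|\varphi|\le\rho$ is likewise at most
$\omega(\rho)^{k^3}/\E W$.

It remains to show $\E W\ge e^{-CT^2}$, where in (a) we take $\phi=\varphi^1$
and $T=2k$. In both cases $\E\phi\ge2k-T$ on $B$. By \eqref{eq:green} and a
union bound, the symmetric event $\{\max_B|\phi-\E\phi|\le2k+C'\}$ has
probability at least $1/2$. Translate it by a function with zero boundary
values and energy $O(T^2)$ that equals $T+C'+R$ on $B$. By the Cameron--Martin
formula and Jensen's inequality, the translate has probability at least
$e^{-CT^2}$. On the translate, $\phi\ge R$ on $B$, so $W=1$.
\end{proof}

The second input bounds the norm from above. For a probability measure $\mu$
on $\Lambda_n$, write $\mu(f)=\sum_x\mu(x)f(x)$ and
$G(\mu)=\sum_{x,y}\mu(x)\mu(y)G(x,y)$.

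\begin{lemma}\label{lem:upper}
For all $x$, $\|\varphi(x)\|_{L^p(Q_n)}\le C_p\,\ell(x)$. If $\mu$ is
supported in $B_9$, then
\[
 (|\mu(\varphi)|-2k)_+\prec1+G(\mu)^{1/2}.
\]
\end{lemma}
\begin{proof}
Let $\Prob^+$ be the law of the scalar field $\phi$ conditioned on
$\phi\ge R$ in $\Lambda_n$. Fix a unit vector $e$. Given $\Pi_e\varphi$, the
field $e\cdot\varphi$ is a free field with one-site weights, so it satisfies
the FKG inequality. Conditioning it to be at least $R$ everywhere produces
$\Prob^+$. Therefore $\Prob^+$ stochastically dominates $e\cdot\varphi$.

Put $F=2\ell+\log\ell$. This is a positive, increasing, concave function of
$d\ge0$, and $d$ is concave on the box. Hence $f=(R+F)\mathbf1_{\Lambda_n}$
satisfies $Lf\ge0$. Tilting $\Prob^+$ by the increasing function
$\exp(\beta\sum\phi\,Lf)$ gives
\[
 \E^+\phi(x)\le f(x)+\E[\phi(x)\mid\phi\ge-F]
            =f(x)+\sum_yG(x,y)\lambda(y).
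\]
The equality is Gaussian integration by parts, with $\lambda(y)$ the
conditional density of $\phi(y)$ at $-F(y)$. By FKG, removing the constraints
at the other sites can only increase this density. So \eqref{eq:green} yields
\[
 \lambda(y)\le Ce^{-F(y)^2/(2G(y,y))}\le C(2+d(y))^{-2}\ell(y)^{-2}.
\]
Let $d_1,\dots,d_4$ be the distances to the four sides of
$\partial\Lambda_n$, and put $v=\sum_i(2-1/\log(2+d_i))$ on $\Lambda_n$.
Then $0\le v\le8$ and $Lv\ge c(2+d)^{-2}\ell^{-2}$. The maximum principle
gives $G\lambda\le C$, so $\E^+\phi\le F+C$.

The measure $\Prob^+$ is a Gaussian measure restricted to a convex set. By the
Brascamp--Lieb inequality~\cite{BL}, $\mu(\phi)$ has variance at most $G(\mu)$
under every linear exponential tilt of $\Prob^+$. Consequently
\[
 Q_n\bigl(e\cdot\mu(\varphi)\ge\mu(F)+C+s\bigr)\le e^{-s^2/(2G(\mu))},
 \qquad s\ge0 .
\]
Point masses and signed coordinate vectors give the first claim. For the
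second, take a union bound over a $k^{-1}$-net of $S^{m-1}$, and use
$|w|\le(1+k^{-2})\max_ee\cdot w$.
\end{proof}

For $v,w\in\R^m$, let $v\wedge w$ be the matrix $wv^T-vw^T$. For a real
function $g$ on the edges inside $\Lambda_n$, define the \emph{current}
\[
 J_g(\varphi)=\sum_{xy}g_{xy}\,\varphi(x)\wedge\varphi(y).
\]
The third input says that the current is no larger than a white noise.

\begin{lemma}\label{lem:current}
For every $g$,
$\|J_g(\varphi)\|_{L^p(Q_n)}\le C_p\bigl(\sum_{xy}g_{xy}^2\ell(x)^2\bigr)^{1/2}$.
\end{lemma}
\begin{proof}
Condition on all the norms, and put
$K_{xy}=\beta|\varphi(x)||\varphi(y)|$. For orthogonal matrices $O_{xy}$, let
\[
 Z(O)=\int\exp\Bigl\{\sum_{xy}K_{xy}\,\sigma(x)\cdot O_{xy}\sigma(y)\Bigr\}
        \prod_xd\sigma(x).
\]
Expand the exponential and integrate each spin. Odd moments on the sphere
vanish, and each even moment tensor is a positive multiple of a sum over
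pairings. Thus $Z(O)$ is a sum, with nonnegative coefficients independent of
$O$, of products of traces of orthogonal matrices. Each trace is at most $m$
in absolute value, and equals $m$ when $O\equiv I$. This proves the
diamagnetic inequality $Z(O)\le Z(I)$.

Take $O_{xy}=\exp(\lambda g_{xy}A)$ with $\lambda\in\R$ and
$A=e_i\wedge e_j$. Since $\|e^{\theta A}-I-\theta A\|\le\theta^2/2$, we get
\[
 \EQ\Bigl[\exp\Bigl\{\lambda\sum_{xy}g_{xy}K_{xy}\,
     \sigma(x)\cdot A\sigma(y)\Bigr\}\Bigm||\varphi|\Bigr]
 \le\exp\Bigl\{\frac{\lambda^2}2\sum_{xy}g_{xy}^2K_{xy}\Bigr\}.
\]
Each entry of $\beta J_g$ is therefore conditionally sub-Gaussian with
variance parameter $\sum g_{xy}^2K_{xy}$. Minkowski's inequality and
Lemma~\ref{lem:upper} finish the proof.
\end{proof}

We record two identities for the current. For $f:\Lambda_n\to\R$ and
$v,w\in\R^m$, let $\partial_{v,w}$ be the derivative at $\theta=0$ along
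$\varphi(x)\mapsto e^{\theta f(x)\,v\wedge w}\varphi(x)$. These maps preserve
Lebesgue measure and all the norms. Changing variables gives the Ward identity
\begin{equation}\label{eq:ward}
 \EQ[\partial_{v,w}F]=\beta\,\EQ\bigl[F\;w\cdot J_{\nabla f}(\varphi)v\bigr]
\end{equation}
for $F$ that is smooth along these maps, with $F$ and $\partial_{v,w}F$ of
polynomial growth.

Next, define $\nabla^*g$ by $\sum g\nabla f=\sum f\nabla^*g$. Call $g$
\emph{admissible} on a rectangle $b$ with sides of order $s$ if it is supported
on the edges inside $b$, with $|g|\le C/s$ and $|\nabla^*g|\le C/s^2$. Every
function on $b$ with sum zero and size $O(s^{-2})$ equals $\nabla^*g$ for an
admissible $g$: equalize it first along rows and then along columns.
The $(i,j)$ entry of $J_g(\varphi)$ is $\Bil_g(\varphi^j,\varphi^i)$, where
$\Bil_g$ is the antisymmetric form
\begin{equation}\label{eq:form}
 \Bil_g(f,h)=\sum_{xy}g_{xy}\bigl(f(x)h(y)-f(y)h(x)\bigr)
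 =\sum fh\,\nabla^*g-\sum_{xy}g_{xy}\bigl(h(x)+h(y)\bigr)\nabla_{xy}f .
\end{equation}
For admissible $g$, the Cauchy--Schwarz inequality gives
\begin{equation}\label{eq:bilinear}
 |\Bil_g(f,h)|\le C\bigl(\|f\|_b+\En_b(f)^{1/2}\bigr)\|h\|_b .
\end{equation}

\section{Order on one scale}\label{sec:one}

Lemma~\ref{lem:local}(a) allows the field to differ from a free field by a
function of energy $k^2$. That is enough energy to turn a vector of length
$2k$ through a large angle. We now exclude this.

Fix a small $\eps>0$. For a unit vector $e$, call an integer $t\in[6r,7r]$
\emph{$e$-good} if
\begin{gather*}
 |\varphi-2ke|\le\tfrac74k\quad\text{on }\partial B(z,t),\\
 |H_t\varphi-2ke|\le k^{1/2+\eps}\quad\text{and}\quad
 e\cdot H_t\varphi\ge2k-k^\eps\quad\text{on }B_5 .
\end{gather*}
Let $\mathcal A_e$ be the event that some $t$ is $e$-good and that
\[
 |V-e|\le k^{-2},\qquad|a-2ke|\le k^\eps,\qquad
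 \|\varphi-2ke\|_{B_2}\le k^{1/2+\eps}.
\]
Let $\mathcal N$ be a $k^{-2}$-net of $S^{m-1}$ with at most $Ck^{2m}$ points.

\begin{proposition}\label{prop:one}
Under $Q_n$, the event $\bigcup_{e\in\mathcal N}\mathcal A_e$ is overwhelming.
\end{proposition}

The proof uses a property of the unconditioned field, which is established in
Section~\ref{sec:holes}.

\begin{lemma}\label{lem:holes}
Fix $\delta\in(0,1)$ and $\theta>0$. Let $\psi$ be the zero-boundary vector
free field on $B_9$, and let $I\subset B_8$ be a rectangle with sides at least
$r/k^3$. With overwhelming probability, every $v\in\R^m$ with
$|v|\le2k-k^\delta$ lies within distance $\theta$ of $\psi(I)$.
\end{lemma}

\begin{proof}[Proof of Proposition~\ref{prop:one}]
Let $\delta$ be a sufficiently small multiple of $\eps$. In this proof,
$X\lesssim Y$ means $X\le Ck^{C_0\delta}Y$ with an absolute constant $C_0$.
Divide $B_8$ as evenly as possible into a square array of rectangles, with
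$\lceil\sqrt k\rceil$ in each row, and call them \emph{blocks}. Divide it a
second time with $\lceil k^3\rceil$ in each row, and call these rectangles
\emph{cells}. For adjacent blocks $b,b'$, choose $g=g^{bb'}$ admissible on
$b\cup b'$ such that $\sum g\nabla f=\av f_{b'}-\av f_b$ for all $f$.

\smallskip\noindent\emph{Step 1: a typical field plus a function of
controlled energy.}
Let $\mathcal G$ be the set of $\psi:B_9\to\R^m$ with the following
properties.
\begin{enumerate}
\item[(G1)] $|\av\psi_b|\le k^\delta$ and $\|\psi\|_b\le k^{1/2+\delta}$ for
every block $b$ and for $b=B_1$. Also $|J_g(\psi)|\le k^{1+\delta}$ for every
$g=g^{bb'}$.
\item[(G2)] For every cell $I$, every $v$ with $|v|\le2k-k^\delta$ lies within
$\rho/2$ of $\psi(I)$.
\item[(G3)] For at least three quarters of the integers $t\in[6r,7r]$, we have
$|\psi|\le3k/2$ on $\partial B(z,t)$ and $|H_t\psi|\le k^\delta$ on $B_5$.
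\end{enumerate}
The zero-boundary free field on $B_9$ lies in $\mathcal G$ with probability
$1-o(1)$. For (G1), the averages have variance $O(\log k)$ by
\eqref{eq:green}. The quadratic forms $\|\psi\|_b^2$ and $J_g(\psi)$ have
$L^2$ norm $O(k)$. Indeed, for two distinct coordinates $f,h$ of $\psi$, the
term $\sum fh\nabla^*g$ in \eqref{eq:form} has $L^2$ norm $O(k)$, and the
last term has variance $O(\|h\|_{b\cup b'}^2)$ given $h$. Equivalence of
moments for Gaussian polynomials and a union bound give (G1). Property (G2)
follows from Lemma~\ref{lem:holes}. For (G3), a fixed $t$ fails the first
condition with probability at most $Crk^me^{-9k/8}=o(1)$, while
$\E\max_{B_5}|H_t\psi|\le C$ by \eqref{eq:green} and the interior estimate.
Now apply Markov's inequality to the number of failures.

By Gaussian isoperimetry~\cite{Bor}, a set of measure at least $1/2$,
enlarged by the Cameron--Martin ball of radius $\lambda$, has measure at least
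$1-e^{-\lambda^2/2}$. Take $\lambda$ to be a large multiple of $k$ and use
Lemma~\ref{lem:local}(a). With overwhelming $Q_n$-probability,
$\varphi-H_{9r}\varphi$ differs from an element of $\mathcal G$ by a function
of energy $O(k^2)$. By the gradient estimate and Lemma~\ref{lem:upper},
$\En_{B_8}(H_{9r}\varphi)\le C\av{|\varphi|}_{\partial B_9}^2\prec k^2$.
Thus, with overwhelming probability,
\begin{equation}\label{eq:decomp}
 \varphi=\psi+u\ \text{ on }B_9,\qquad\psi\in\mathcal G,\qquad
 \En_{B_8}(u)\lesssim k^2 .
\end{equation}
By the three lemmas of Section~\ref{sec:inputs}, we may also assume that at
most $k^3$ sites of $B_9$ have $|\varphi|\le\rho$, and that
\begin{equation}\label{eq:apriori}
 |\av\varphi_b|\le2k+k^\delta,\qquad|J_g(\varphi)|\le k^{1+\delta}
\end{equation}
for all $b$ and $g$ appearing in (G1). The rest of the proof is deterministic.

\smallskip\noindent\emph{Step 2: the norm of $u$.}
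By \eqref{eq:poincare} and \eqref{eq:decomp}, the number of cells on which $u$
oscillates by more than $\rho/2$ is $\lesssim k^3$. Let $\mathcal S$ be the
union of these cells and of the cells containing a site with
$|\varphi|\le\rho$. Then $|\mathcal S|\lesssim r^2k^{-3}$, and
\begin{equation}\label{eq:lower}
 |u|>2k-k^\delta\qquad\text{on }B_8\setminus\mathcal S .
\end{equation}
Indeed, if this failed at $x$, then (G2) with $v=-u(x)$ would give a site $y$
in the same cell with $|\varphi(y)|\le\rho$. A block has area of order
$r^2/k$, so $\mathcal S$ covers a fraction $\lesssim k^{-2}$ of it. Hence
\begin{equation}\label{eq:lowerL2}
 4k^2-\|u\|_b^2\lesssim k\qquad\text{for every block $b$ and for $b=B_1$.}
\end{equation}
Write $u_b=\av u_b$. We have $|u_b|^2=\|u\|_b^2-\|u-u_b\|_b^2$, and
$|u_b|\le2k+2k^\delta$ by \eqref{eq:apriori} and (G1). Therefore
\begin{equation}\label{eq:radial}
 \bigl||u_b|^2-4k^2\bigr|\lesssim k+\En_b(u).
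\end{equation}

\smallskip\noindent\emph{Step 3: adjacent blocks.}
Let $g=g^{bb'}$, $E=\En_{b\cup b'}(u)$, $v=u-u_b$ and $D=u_{b'}-u_b$.
By \eqref{eq:poincare}, $\|v\|_{b\cup b'}^2+|D|^2\le CE$. Separating the
constant $u_b$ gives
\[
 J_g(\varphi)=u_b\wedge\bigl(D+\av\psi_{b'}-\av\psi_b\bigr)+J_g(v+\psi).
\]
By \eqref{eq:bilinear} and antisymmetry,
\[
 |J_g(v+\psi)-J_g(\psi)|\le C\sqrt E\,\bigl(\sqrt E+\|\psi\|_{b\cup b'}\bigr)
 \lesssim k+E .
\]
With (G1) and \eqref{eq:apriori}, this shows $|u_b\wedge D|\lesssim k+E$.
Since $2u_b\cdot D=|u_{b'}|^2-|u_b|^2-|D|^2$, the bound \eqref{eq:radial}
shows $|u_b\cdot D|\lesssim k+E$. So $|u_b||D|\lesssim k+E$. If $|u_b|\ge k$,
we conclude that
\begin{equation}\label{eq:gain}
 |u_{b'}-u_b|\lesssim1+\En_{b\cup b'}(u)/k .
\end{equation}
If $|u_b|<k$, then \eqref{eq:radial} gives $k\lesssim1+E/k$, and
\eqref{eq:gain} follows from $|D|\le4k$.

\smallskip\noindent\emph{Step 4: summing over blocks.}
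The bound \eqref{eq:gain} is linear in the energy, so it can be summed. There
are $O(k)$ blocks. The Sobolev inequality on a square grid gives
\[
 \inf_{w\in\R^m}\Bigl(\sum_b|u_b-w|^2\Bigr)^{1/2}
 \le C\sum_{b\sim b'}|u_{b'}-u_b|\lesssim k .
\]
Also $\sum_b\|u-u_b\|_b^2\le C\En_{B_8}(u)\lesssim k^2$. Averaging over the
blocks gives $\inf_w\|u-w\|_{B_8}^2\lesssim k$, and hence
$\|u-u_{B_1}\|_{B_8}^2\lesssim k$. Now \eqref{eq:lowerL2} implies
$2k-|u_{B_1}|\lesssim1$. Since $|a-u_{B_1}|\le k^\delta$ and
$|a|\le2k+k^\delta$, we obtain, with $q=u-2kV$,
\begin{equation}\label{eq:rough}
 |a-2kV|\lesssim1,\qquad\|q\|_{B_8}^2\lesssim k,\qquad
 \|\varphi-2kV\|_{B_8}^2\lesssim k .
\end{equation}

\smallskip\noindent\emph{Step 5: a good contour.}
The identity $4k(2k-V\cdot u)=4k^2-|u|^2+|q|^2$, together with
\eqref{eq:lower} and \eqref{eq:rough}, gives
$\av{(2k-V\cdot u)_+}_{B_8}\lesssim1$. Let
$\Gamma_t=\{x:|x-z|_\infty=t+1\}$, a circuit containing $\partial B(z,t)$.
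These circuits are disjoint. By Markov's inequality, some $t\in[6r,7r]$
satisfies both bounds in (G3) as well as
\[
 \|q\|_{\Gamma_t}^2\lesssim k,\qquad
 \av{(2k-V\cdot u)_+}_{\Gamma_t}\lesssim1,\qquad
 r\,\En_{\Gamma_t}(u)\lesssim k^2 .
\]
Summing the increments of $|q|^2$ around the circuit gives
\[
 \max_{\Gamma_t}|q|^2\le\|q\|_{\Gamma_t}^2
   +C\|q\|_{\Gamma_t}\bigl(r\,\En_{\Gamma_t}(u)\bigr)^{1/2}\lesssim k^{3/2}.
\]
Thus $|\varphi-2kV|\le8k/5$ on $\partial B(z,t)$. Harmonic measure from $B_5$
has masses at most $C/r$. So on $B_5$ we have
$|H_t\varphi-2kV|\lesssim\sqrt k$ and $2k-V\cdot H_t\varphi\lesssim1$.
Hence $\mathcal A_e$ occurs for a point $e\in\mathcal N$ nearest to $V$.
\end{proof}

\section{Linearizing the current}\label{sec:linear}

Inside a good contour, the cost of the conditioning for the longitudinal
component falls from $k^2$ to $k^{2\eps}$. This suffices, because the
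nonlinear part of the relevant current is linear in that component.

\begin{proposition}\label{prop:linear}
We have $|a|-2k\prec1$ and $\varphi(z)-2kV\prec\sqrt k$. If $g$ is admissible
on $B_2$, then
\begin{equation}\label{eq:linear}
 \sum g\nabla\varphi\prec1,\qquad
 J_g(\varphi)V=2k\,\Pi_V\sum g\nabla\varphi+O_\prec(\sqrt k).
\end{equation}
\end{proposition}
\begin{proof}
All the variables in the statement have $L^p$ norms $O(k^2)$, by
Lemmas~\ref{lem:upper} and~\ref{lem:current}. By Proposition~\ref{prop:one},
it is enough to fix $e\in\mathcal N$ and prove the bounds on $\mathcal A_e$,
with an extra factor $k^{C\eps}$, after intersecting with overwhelming events.
The bound on $|a|$ is immediate.

Write $\varphi=\alpha e+\eta$ with $\eta=\Pi_e\varphi$. On $B_5$ decompose
\[
 \alpha=2k+h+\zeta,\qquad h=H_{5r}\alpha-2k,\qquad\zeta=\alpha-H_{5r}\alpha .
\]
Let $\tau$ be the largest $e$-good integer, when there is one. The event
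$\{\tau=t\}$ depends only on the field outside $B(z,t)$. On this event,
condition on that field and on all of $\eta$. Then $\alpha$ has positive
boundary values, and its law is as in Lemma~\ref{lem:local}(b), with
\[
 \omega_x(s)=\omega\bigl((s^2+|\eta(x)|^2)^{1/2}\bigr),\qquad T=k^\eps .
\]
A linear functional of $\zeta$ therefore exceeds $k^{2\eps}$ times its
free-field standard deviation with conditional probability at most
$2\exp(Ck^{2\eps}-k^{4\eps}/2)$. The standard deviation is the norm of the
functional on the Cameron--Martin space. We bound it by \eqref{eq:bilinear}
and the Poincar\'e inequality for functions vanishing off $B_5$. We may thus
assume that
\begin{equation}\label{eq:zeta}
 |\av\zeta_{B_1}|+\Bigl|\sum g\nabla\zeta\Bigr|\le Ck^{2\eps},\qquad
 |\Bil_g(\zeta,\eta)|\le Ck^{2\eps}\|\eta\|_{B_2}.
\end{equation}

We next bound $h$. For $x\in\partial B(z,\lfloor9r/2\rfloor)$, harmonic
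measure $\mu$ on $\partial B_5$ from $x$ has $G(\mu)\le C$. Hence
$h(x)_+\prec1$ by Lemma~\ref{lem:upper}. On $B_4$, the function $h$ is at most
a constant times the average of these variables. We may therefore assume that
$h\le k^\eps$ on $B_4$. On the other hand,
\[
 \av h_{B_1}=e\cdot a-2k-\av\zeta_{B_1}\ge-Ck^{2\eps}.
\]
Harnack's inequality for $k^\eps-h$ gives $|h|\le Ck^{2\eps}$ on $B_3$. The
gradient estimate then gives $\En_{B_2}(h)^{1/2}\le Ck^{2\eps}$.

By antisymmetry,
\[
 J_g(\varphi)e=\Bil_g(\alpha,\eta)
   =2k\sum g\nabla\eta+\Bil_g(h,\eta)+\Bil_g(\zeta,\eta).
\]
On $\mathcal A_e$ we have $\|\eta\|_{B_2}\le k^{1/2+\eps}$. By
\eqref{eq:bilinear} and \eqref{eq:zeta}, the last two terms are
$O(k^{1/2+3\eps})$. Lemma~\ref{lem:current} lets us assume
$|J_g(\varphi)|\le k^{1+\eps}$, and so $|\sum g\nabla\eta|\le Ck^\eps$.
The bounds on $h$ and $\zeta$ give $|\sum g\nabla\alpha|\le Ck^{2\eps}$.
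Since $|V-e|\le k^{-2}$, this proves \eqref{eq:linear}.

It remains to bound $\xi=\varphi(z)-2ke$. Let $e''$ range over an orthonormal
basis of $e^\perp$, and put $e'=(2e\pm e'')/\sqrt5$. On $\{\tau=t\}$,
\[
 e'\cdot\varphi\ge(4/\sqrt5-7/4)k>0\qquad\text{on }\partial B(z,t).
\]
Condition now on the field outside $B(z,t)$ and on $\Pi_{e'}\varphi$. The
first claim of Lemma~\ref{lem:local}(b) compares $e'\cdot\varphi(z)$ with a
Gaussian of variance at most $k+C$ and mean at least
$2k\,e'\cdot e-k^{1/2+\eps}$. So we may assume that
$e'\cdot\xi\ge-2k^{1/2+\eps}$ for all these $e'$. By Lemma~\ref{lem:upper},
we may also assume that $e\cdot\xi\le k^{1/2+\eps}$. Together these
inequalities imply $|\xi|\le Ck^{1/2+\eps}$.
\end{proof}

\section{Summation over scales and long-range order}\label{sec:sum}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We may assume $\eps<1/2$. For bounded $d(x)$, the estimate
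\eqref{eq:profile} follows from Lemma~\ref{lem:upper}. So let $d(x)$ be large.

We join $x$ to the origin by a chain of growing boxes. Put $z_0=x$, and write
$r_i,k_i,a_i,V_i$ for the quantities attached to $z_i$. Let $z_{i+1}$ be the
Euclidean projection of $z_i$ onto the box centered at the origin with radius
$(|z_i|_\infty-\lfloor r_i/2\rfloor)_+$. Stop at $z_N=0$. Except at the last
step, $d(z_{i+1})=d(z_i)+\lfloor r_i/2\rfloor$. Hence $k_i\asymp k_0+i$, the
boxes $B(z_i,2r_i)$ have bounded overlap, and
$B(z_{i+1},r_{i+1})\subset B(z_i,2r_i)$. Choose $g_i$ admissible on
$B(z_i,2r_i)$ with $\sum g_i\nabla\varphi=a_{i+1}-a_i$, and put
$J_i=J_{g_i}(\varphi)$.

Apply Proposition~\ref{prop:linear} at $z_i$ and $z_{i+1}$, with $\prec$
referring to $k_i$. The variables $a_{i+1}-a_i$, $|a_i|-2k_i$ and
$|a_{i+1}|-2k_i$ are all $O_\prec(1)$. Therefore
\begin{equation}\label{eq:step}
 V_{i+1}-V_i\prec k_i^{-1}.
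\end{equation}
Moreover,
\[
 \Pi_{V_i}(a_{i+1}-a_i)
 =|a_{i+1}|\bigl(V_{i+1}-V_i+\tfrac12|V_{i+1}-V_i|^2V_i\bigr)
 =2k_i(V_{i+1}-V_i)+O_\prec(k_i^{-1}).
\]
Substitution in \eqref{eq:linear} gives
\begin{equation}\label{eq:recursion}
 V_{i+1}-V_i=\frac{J_iV_i}{4k_i^2}+O_\prec(k_i^{-3/2}).
\end{equation}

Let $S_i=\sum_{j=i}^{N-1}J_j/(4k_j^2)$. This is a single current, so
Lemma~\ref{lem:current} and bounded overlap give
\[
 \|S_i\|_{L^p(Q_n)}\le C_p\Bigl(\sum_{j\ge i}k_j^{-2}\Bigr)^{1/2}
 \le C_pk_i^{-1/2}.
\]
This is the cancellation between scales. Summation by parts gives
\[
 \sum_{i=0}^{N-1}\frac{J_iV_i}{4k_i^2}
   =S_0V_0+\sum_{i=1}^{N-1}S_i(V_i-V_{i-1}).
\]
By \eqref{eq:step} and H\"older's inequality, the $i$th term of the last sum
is $O_\prec(k_i^{-3/2})$. Summing \eqref{eq:recursion}, we obtain
\[
 \|V_N-V_0\|_{L^p(Q_n)}\le Ck_0^{-1/2}+C\sum_{i\ge0}(k_0+i)^{-3/2+\eps}
 \le Ck_0^{-1/2+\eps}.
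\]
The direction $V_N$ is attached to the origin and does not depend on $x$.
Since $\varphi(x)-2k_0V_0\prec\sqrt{k_0}$ and $k_0=\ell(x)+O(1)$, we have
proved \eqref{eq:profile} with $V_N$ in place of $U_n$.

Average that estimate over all $x\in\Lambda_n$. Use
$\av\ell_{\Lambda_n}=\log n+O(1)$ and the inequality
\begin{equation}\label{eq:unit}
 \Bigl|\frac w{|w|}-e\Bigr|\le\frac2\lambda|w-\lambda e|
 \qquad(w\ne0,\ |e|=1,\ \lambda>0).
\end{equation}
This gives $\|U_n-V_N\|_{L^p(Q_n)}\le C(\log n)^{-1/2+\eps}$. As
$\ell(x)\le C\log n$, we obtain \eqref{eq:profile}.

We turn to \eqref{eq:LRO}. By \eqref{eq:profile} and \eqref{eq:unit},
\begin{equation}\label{eq:spin}
 \|\sigma(x)-U_n\|_{L^2(Q_n)}\le C\ell(x)^{-1/2+\eps}.
\end{equation}
Choose $d_1$ so that $\EQ[\sigma(x')\cdot\sigma(y')]\ge1/2$ whenever
$d(x'),d(y')\ge d_1$. Join arbitrary $x,y$ to such sites $x',y'$ by paths of
at most $2d_1$ edges each. If the box has no such site, take $x'=y'=0$.

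Given $|\varphi^1|$ and the other coordinates, the signs of $\varphi^1$ form
an Ising model with couplings $\beta|\varphi^1(u)||\varphi^1(v)|$. Write
$\kappa(u,v)\in[0,1]$ for its two-point function. By rotation invariance,
\[
 \EQ[\sigma(u)\cdot\sigma(v)]
   =m\,\EQ\bigl[|\sigma^1(u)||\sigma^1(v)|\,\kappa(u,v)\bigr].
\]
In particular $\EQ\kappa(x',y')\ge1/(2m)$. Each $\sigma(u)$ is uniform on the
sphere. By association, $|\varphi^1(u)|$ is stochastically larger under $Q_n$
than under $\Prob$. Hence there is a constant $\delta>0$ such that, outside an
event of probability $1/(4m)$, both $|\sigma^1|$ and $|\varphi^1|$ exceed
$\delta$ on the two paths. In that case Griffiths' inequalities give
$\kappa(x,y)\ge\tanh(\beta\delta^2)^{4d_1}\kappa(x',y')$. Thus
$\EQ[\sigma(x)\cdot\sigma(y)]\ge\frac14\delta^2\tanh(\beta\delta^2)^{4d_1}$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:rate}]
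The upper bound follows from \eqref{eq:spin}. The lower bound is the
Mermin--Wagner argument. Choose $f$ supported in $B(x,d(x)-1)$, with $f(x)=1$
and energy at most $C/\ell(x)$. Then $f(y)=0$. Apply \eqref{eq:ward} with
$v=e_1$, $w=e_2$ and $F=\sigma(y)\cdot(e_1\wedge e_2)\sigma(x)$. The left side
is $-(2/m)\EQ[\sigma(x)\cdot\sigma(y)]$, which is bounded away from zero by
\eqref{eq:LRO}. Since $|F|\le|\sigma(x)-\sigma(y)|$, Lemma~\ref{lem:current}
bounds the absolute value of the right side by
$C\ell(x)^{1/2}\|\sigma(x)-\sigma(y)\|_{L^2(Q_n)}$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:gibbs}]
Tightness follows from Lemma~\ref{lem:upper}. The conditional law in a finite
set is continuous, in total variation, in the finitely many adjacent values.
So every limit point $\mu$ is an $O(m)$-invariant Gibbs state. In particular
$\varphi(x)\ne0$ almost surely, and spin correlations pass to the limit.

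By \eqref{eq:spin}, $\sigma(y)$ is Cauchy in $L^2(\mu)$ as $y_2\to\infty$.
Its limit $U$ is uniform on $S^{m-1}$. It is tail measurable, being an almost
sure limit along a subsequence. Conditioning a Gibbs state on a tail variable
gives Gibbs states almost surely~\cite[Chapter~7]{Geo}. By invariance we can
choose the conditional laws $\mu_e=\mu(\,\cdot\mid U=e)$ equivariantly under
$O(m)$. Then every $\mu_e$ is a Gibbs state concentrated on $\{U=e\}$.
Invariance under the stabilizer of $e$ gives $\E_{\mu_e}\sigma(x)=M(x)e$, with
\[
 M(x)=\E_\mu[\sigma(x)\cdot U]
     =\lim_{y_2\to\infty}\E_\mu[\sigma(x)\cdot\sigma(y)].
\]
The claims about $M$ follow from \eqref{eq:LRO} and \eqref{eq:spin}.
\end{proof}

\section{The Goldstone modes}

The Neumann condition appears because the function $f$ in the Ward identity
\eqref{eq:ward} need not vanish at the boundary.

\begin{proof}[Proof of Theorem~\ref{thm:neumann}]
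In this proof $k=\log n$. Fix $\chi$, and choose
$\gamma\in C_c^\infty(\Lambda;\R^2)$ with $-\operatorname{div}\gamma=\chi$.
Let $g_{xy}$ be the line integral of $\gamma$ from $x/n$ to $y/n$. Then
$\nabla^*g(x)=n^{-2}\chi(x/n)+O(n^{-3})$. A partition of unity writes $g$ as a
sum of boundedly many functions, each admissible on the box $B_2$ of some $z$
with $d(z)\asymp n$. For such $z$, Proposition~\ref{prop:linear} and
\eqref{eq:profile} give $V-U_n\prec k^{-1/2}$. So \eqref{eq:linear} and
Lemma~\ref{lem:current} imply
\begin{equation}\label{eq:XJ}
 Y_n(\chi)\prec1,\qquad
 X_n(\chi)=\frac{J_g(\varphi)U_n}{2k}+O_\prec(k^{-1/2}).
\end{equation}

The function $f=f_\chi$ is smooth on $\overline\Lambda$, by even reflection.
The vector field $\nabla f-\gamma$ is divergence free and tangent to the
boundary. It therefore equals $\nabla^\perp s$ for some
$s\in H_0^1(\Lambda)$. Approximating $s$ by elements of
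$C_c^\infty(\Lambda)$, we can choose $\gamma$ with
$\|\nabla f-\gamma\|_{L^2}$ arbitrarily small. Put $f_n(x)=f(x/n)$ on
$\Lambda_n$. By Lemma~\ref{lem:current},
\[
 \limsup_nk^{-1}\|J_g(\varphi)-J_{\nabla f_n}(\varphi)\|_{L^2(Q_n)}
 \le C\|\nabla f-\gamma\|_{L^2}.
\]
It follows that $X_n(\chi)$ is bounded in $L^2(Q_n)$ and that
\begin{equation}\label{eq:gradient}
 X_n(\chi)-\frac{J_{\nabla f_n}(\varphi)U_n}{2k}\longrightarrow0
 \qquad\text{in }L^2(Q_n).
\end{equation}

Take test functions $\chi_1,\dots,\chi_q$. To work with smooth observables,
put
\[
 \widetilde U=\frac{\av\varphi_{\Lambda_n}}{2k},\qquad
 \widetilde X_j=Y_n(\chi_j)-\bigl(Y_n(\chi_j)\cdot\widetilde U\bigr)\widetilde U .
\]
By \eqref{eq:profile} and \eqref{eq:XJ}, these differ from $U_n$ and
$X_n(\chi_j)$ by $O_\prec(k^{-1/2})$. Consider the derivative associated with
$f_n$. We have $\partial_{v,w}\widetilde U\prec1$, and \eqref{eq:profile}
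gives
\[
 \partial_{v,w}Y_n(\chi_j)
   =2k\Bigl(\int\chi_jf\Bigr)(v\wedge w)U_n+O_\prec(\sqrt k).
\]
The main term is orthogonal to $U_n$, so the same formula holds for
$\partial_{v,w}\widetilde X_j$.

Let $F=\Psi(\widetilde U)\exp(\mathrm i\sum_j\xi_j\cdot\widetilde X_j)$, with
$\Psi\in C_c^\infty(\R^m)$ and $\xi_j\in\R^m$. Apply \eqref{eq:ward} to
$\widetilde U^iF$ with $v=e_i$, sum over $i$, and divide by $2k$. Using
$(U_n\wedge w)U_n=\Pi_{U_n}w$ and \eqref{eq:gradient}, we find
\[
 \EQ[F\,w\cdot X_n(\chi)]
 =2\pi\mathrm i\sum_j\Bigl(\int\nabla f_{\chi_j}\cdot\nabla f_\chi\Bigr)
   \EQ[F\,\xi_j\cdot\Pi_{U_n}w]+o(1).
\]
Take $\chi=\chi_1,\dots,\chi_q$ in turn, and pass to a subsequential limit
$(U,X_1,\dots,X_q)$. The $L^2$ bound justifies the passage. Since $\Psi$ is
arbitrary, the conditional characteristic function $\Theta$ of $(X_j)$ given
$U$ satisfies
\[
 \nabla_{\xi_l}\Theta
 =-2\pi\sum_j\Bigl(\int\nabla f_{\chi_j}\cdot\nabla f_{\chi_l}\Bigr)
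   \Pi_U\xi_j\;\Theta,\qquad\Theta(0)=1 .
\]
The only solution is the characteristic function of
$(\Pi_U\Phi(\chi_j))_j$ given $U$.
\end{proof}

\section{The range of the unconditioned field}\label{sec:holes}

It remains to prove Lemma~\ref{lem:holes}. We use the theorem of Bramson and
Zeitouni~\cite{BZ}. In our normalization, it states that the maximum of the
scalar zero-boundary field on $B(0,t)$, minus
\[
 \mathfrak m(t)=2\log t-\tfrac34\log\log t,
\]
is tight over $t\ge3$.

\begin{proof}[Proof of Lemma~\ref{lem:holes}]
Put $s=\lfloor r/k^{m+4}\rfloor$, and let $\psi_0$ be the zero-boundary vector
field on $B(0,s)$. We first show that
\begin{equation}\label{eq:hit}
 \Prob\bigl(|\psi_0(x)-w|\le\theta/4\text{ for some }x\in B(0,s/k)\bigr)
 \ge ck^{-m/2}\qquad\text{if }|w|\le2k-k^\delta/2 .
\end{equation}
By rotation, assume $w=|w|e_1$. Since $\mathfrak m(s/k)=2k-O(\log k)$, there
is an integer $t\in[3,s/k]$ with $\mathfrak m(t)=|w|+O(1)$. Let
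$\phi=\psi_0^1$, $Z=\max_{B(0,t)}\phi$ and $\lambda^2=\log(s/t)$, so that
$1\le\lambda^2\le k$.

On $B(0,t)$, the field $\phi$ is a zero-boundary field plus an independent
centered Gaussian field. Evaluating at the maximizer of the former gives
$\Prob(Z\ge|w|-C)\ge2/5$. Make the same decomposition on $B(0,2t)$. The
harmonic part has variance $O(\lambda^2)$ on $B(0,3t/2)$. By the interior
estimate, its maximal absolute value on $B(0,t)$ has mean $O(\lambda)$.
Hence $\Prob(Z\le|w|+C\lambda)\ge9/10$, and so
$\Prob(|Z-|w||\le C\lambda)\ge3/10$.

Let $f$ be the equilibrium potential of $B(0,t)$ in $B(0,s)$. Its energy is of
order $\lambda^{-2}$. Projecting on $f$ in the Cameron--Martin space gives
$\phi=\xi f+\phi'$, where $\xi$ is a centered Gaussian with variance of order
$\lambda^2$, independent of $\phi'$. Since $f=1$ on $B(0,t)$, the variable
$Z-\xi$ is independent of $\xi$. It lies within $C'\lambda$ of $|w|$ with
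probability at least $1/4$. Integrating over $\xi$ gives
\[
 \Prob\bigl(|Z-|w||\le\theta/8\bigr)\ge c/\lambda\ge ck^{-1/2}.
\]
Given $\phi$, the other $m-1$ coordinates at its maximizer are independent
centered Gaussians with variance at most $k+C$. Their Euclidean norm is at
most $\theta/8$ with probability at least $ck^{-(m-1)/2}$. This proves
\eqref{eq:hit}.

Now place $\lceil k^m\rceil$ disjoint nonadjacent boxes $B(y_i,s)$ in $I$.
On the $i$th box write $\psi=h_i+\psi_i$, where the $\psi_i$ are independent
zero-boundary fields, independent of all the harmonic parts $h_j$. The
variance of $h_i$ on $B(y_i,3s/4)$ is $O(\log k)$. By the interior estimate,
$\max_{B(y_i,s/2)}|h_i|$ has every $L^p$ norm $O(\sqrt{\log k})$. With
overwhelming probability it is at most $k^\delta/2$ for every $i$. The
gradient estimate then gives $|h_i-h_i(y_i)|\le\theta/4$ on $B(y_i,s/k)$.

Condition on harmonic parts with these properties, and fix $v$ with
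$|v|\le2k-k^\delta$. Apply \eqref{eq:hit} with $w=v-h_i(y_i)$. The probability
that no box contains a site with $|\psi-v|\le\theta/2$ is at most
$\exp(-ck^{m/2})$. A union bound over a $\theta/2$-net of the ball, with
$O(k^m)$ points, completes the proof.
\end{proof}

\section{Further questions}

Corollary~\ref{cor:rate} determines the rate of alignment only up to a factor
$\ell(x)^{o(1)}$. For $x$ near the middle of a side, with
$1\ll\ell(x)\ll\log n$, a spin-wave computation with Neumann boundary
conditions suggests
\[
 1-\EQ[\sigma(x)\cdot U_n]\sim\frac{3(m-1)}{8\,\ell(x)}.
\]
We have not proved this. It would require cancellation among the error terms
in \eqref{eq:recursion} as well.

Corollary~\ref{cor:gibbs} describes every half-plane limit, but does not show
that the limit is unique. Is there exactly one Gibbs state in which
$\varphi(x)/\log x_2\to2e$?

Finally, the geometry of the square enters through the superharmonicity of
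$\ell$ in Lemma~\ref{lem:upper}, the bounds \eqref{eq:green}, and the chain of
boxes. For a general unbounded subset of $\Z^2$, one may ask whether the
symmetry is broken exactly when the network with conductances
$\E[\varphi(x)\cdot\varphi(y)]$ is transient.

\end{document}
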